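\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{teo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\numberwithin{equation}{subsection}

\newcommand{\Ow}{\mathcal{O}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Un}{\mathcal{U}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Pj}{\mathbb{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\RZ}[1]{\langle #1\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\gl}{gl}

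\title{Smith theory modulo $q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Smith theory for automorphisms of order $p$ in characteristic $p$ from slope $0$ to all slopes less than $1$. If an elementary abelian $p$-group acts on a projective $\Fq$-scheme whose structure sheaf has the cohomology of a point, for example on a smooth projective rational variety, then the number of rational fixed points is $1$ modulo $q$. If it acts on an affine space of positive dimension, by polynomials of any degree, then this number is divisible by $q$. We also prove a Smith--Floyd inequality for slopes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{} Smith theory \cite{Sm}, \cite{Fl} bounds the mod $p$ cohomology of the fixed locus of a finite $p$-group by that of the ambient space. It was carried over to \'etale cohomology by Symonds \cite{Sy} away from the characteristic, and by Serre \cite{Se} and Illusie--Zheng \cite{IZ} in general. Over a finite field $\Fq$ of characteristic $p$, this theory sees only the Frobenius eigenvalues which are $p$-adic units, and hence only the number of rational points modulo $p$. The congruences of Ax \cite{Ax}, Esnault \cite{Es} and Berthelot--Bloch--Esnault \cite{BBE}, on the other hand, hold modulo $q$.

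The problem treated in this text is whether Smith theory extends to all eigenvalues which are not divisible by $q$, so that such congruences pass to fixed loci. We solve it in every dimension for automorphisms of order $p$, and more generally for elementary abelian $p$-groups. The closest earlier works, besides those just cited, are the study of wild fixed loci on surfaces by Dolgachev and Keum \cite{DK} and the existence theorems for fixed points of Haution \cite{Ha}. We know of no earlier general result on the positive slopes of fixed loci, even for affine spaces, and we have not found the problem stated in print in this generality.

\subsection{} We begin with the two known statements. The first is Smith's theorem, in which $p$ is allowed to be the characteristic.

\begin{teo}[\cite{Se}, Th. 7.5]\label{serre} Let a finite $p$-group $G$ act on a quasi-projective variety $X$ over an algebraically closed field. If $X$ has the \'etale $\Z/p$-cohomology of a point, then so does $X^G$.
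\end{teo}

Now let $k$ be a perfect field of characteristic $p$. We write $H^i_c(U)^{<1}$ for the part of slope less than $1$ of the compactly supported rigid cohomology of a $k$-scheme $U$, and we drop the subscript when $U$ is proper.

\begin{teo}[\cite{BBE}, Th. 1.1 and Cor. 1.6]\label{bbe} Let $f : X' \to X$ be a morphism of proper $k$-schemes which induces an isomorphism $H^*(X,\Ow_X) \to H^*(X',\Ow_{X'})$. Then $H^*(X)^{<1} \to H^*(X')^{<1}$ is an isomorphism. If $k = \Fq$, then $|X'(\Fq)| \equiv |X(\Fq)|$ modulo $q$.
\end{teo}

There is no analogue of Theorem \ref{bbe} for the fixed loci of automorphisms of order prime to $p$, as a rotation of $\Pj^1$ shows. For a $p$-group, counting orbits gives the congruence modulo $p$ and nothing more.

\subsection{} Our main result is that Theorem \ref{bbe} does pass to wild fixed loci. No smoothness is assumed.

\begin{teo}[cf. \ref{proofmain}]\label{main} Let $E$ be a finite elementary abelian $p$-group, and let $f : X' \to X$ be an $E$-equivariant morphism of projective $k$-schemes which induces an isomorphism $H^*(X,\Ow_X) \to H^*(X',\Ow_{X'})$. Then
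$$
H^*(X^E)^{<1} \to H^*(X'^E)^{<1}
$$
is an isomorphism. If $k = \Fq$, then $|X'^E(\Fq)| \equiv |X^E(\Fq)|$ modulo $q$.
\end{teo}

By Chatzistamatiou and R\"ulling \cite{CR}, this applies to every equivariant birational morphism between smooth projective varieties. When the target is a point we obtain:

\begin{cor}\label{acyclic} Let $X$ be a projective $\Fq$-scheme with $H^0(X,\Ow_X) = \Fq$ and $H^i(X,\Ow_X) = 0$ for $i>0$. For any action of an elementary abelian $p$-group $E$ on $X$, we have $|X^E(\Fq)| \equiv 1$ modulo $q$.
\end{cor}

The hypothesis holds for smooth projective geometrically rational varieties \cite{CR}, and for complete intersections in $\Pj^N$ whose degrees add up to at most $N$. We next give an affine counterpart, which resembles Ax's theorem but involves no bound on degrees.

\begin{teo}[cf. \ref{open}]\label{affine} Let $n \geq 1$, and let an elementary abelian $p$-group $E$ act on $\A^n_k$. Then $H^*_c((\A^n_k)^E)^{<1}$ vanishes. In particular, the number of fixed points in $\Fq^n$ of a polynomial automorphism of $\A^n_{\Fq}$ of order $p$ is divisible by $q$.
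\end{teo}

Finally, we have a quantitative statement. For an $F$-isocrystal $M$ with slopes $\lambda_1,\dots,\lambda_d$ in $[0,1)$, repeated according to their multiplicities, set $m(M) = \sum_j (1-\lambda_j)$. For a smooth projective curve $C$, the number $m(H^1(C)^{<1})$ is the genus of $C$.

\begin{teo}[cf. \ref{prooffloyd}]\label{floyd} Assume that $k$ is finite, and let $G = \Z/p$ act on a projective $k$-scheme $X$. For every $i$ we have
$$
m\left(H^i(X^G)^{<1}\right) \leq \sum_{j \geq i} \dim_k H^j(X,\Ow_X).
$$
\end{teo}

Example \ref{k3} is a surface for which this bound is attained, and whose fixed locus has slope $\frac12$ although $H^i(X)^{<1}$ vanishes for $i>0$. Thus the hypotheses on coherent cohomology cannot be replaced with hypotheses on slopes. For the same reason, the usual induction on the order of the group is not available, and we do not know whether Theorem \ref{main} holds for $\Z/p^2$.

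\subsection{} The method is as follows. By \cite{BBE}, the slopes less than $1$ are computed by the cohomology of the sheaf $W\Ow_X$ of Witt vectors, with $p$ inverted. Smith theory rests on Tate cohomology, and the Tate cohomology of $W\Ow_X$ disappears when $p$ is inverted. We therefore exchange the two operations, and take the Witt vectors of the Tate construction of $\Ow_X$. The latter is a sheaf of $\mathbb{E}_\infty$-rings. We define its Witt vectors as $p$-typical curves on its spectrum of units, following Cartier's description of ordinary Witt vectors (compare \cite{AM}).

The resulting object has two filtrations. The layers of the first are copies of the Tate construction, so they are controlled by $H^*(X,\Ow_X)$. The layers of the second are the homotopy sheaves. In degree $0$ we find the Witt vectors of a thickening of the wild locus, while in positive degrees we find sheaves killed by $p$, \emph{whatever the length of the Witt vectors}. The theorems follow by comparing the two filtrations as the length grows.

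\subsection{} Section \ref{secwitt} constructs the Witt vectors of an $\mathbb{E}_\infty$-algebra. Section \ref{sectame} applies them to the action of an arbitrary finite group. Theorems \ref{main} and \ref{floyd} are deduced in Section \ref{secproj}. For Theorem \ref{affine} we must work with singular equivariant compactifications. Section \ref{secmod} proves the vanishing theorem which makes this possible without resolution of singularities, and Section \ref{secaff} concludes.

\subsection{Conventions and notation}\label{conv} Throughout, $k$ is a perfect field of characteristic $p>0$, with ring of Witt vectors $W$, and $K = W[1/p]$. Groups are finite and act by $k$-automorphisms. For an ideal $I$ in a ring, $W_rI$ and $WI$ denote the groups of Witt vectors, of length $r$ and of infinite length, with components in $I$. Complexes of abelian groups are regarded as spectra, so that $H^i = \pi_{-i}$.

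Let $X$ be a proper $k$-scheme, let $\I$ be a coherent ideal, and let $U$ be the complement of its zero locus. We use the following facts from \cite{BBE}.
\begin{enumerate}
\item[$(a)$] The $W$-modules $H^i(X,W_r\I)$ have finite length, and their limit is $H^i(X,W\I)$ (\S 2).
\item[$(b)$] The space $H^i(X,W\I)_K$ is finite dimensional, has slopes in $[0,1)$, and is functorially isomorphic to $H^i_c(U)^{<1}$ (Th. 1.1, Prop. 2.10). It is unchanged if $\I$ is replaced with an ideal having the same radical (Prop. 2.1).
\item[$(c)$] If $X$ is a union of closed subschemes $X_1,\dots,X_s$, then the complex $\bigoplus_i W\Ow_{X_i,K} \to \bigoplus_{i<j} W\Ow_{X_i \cap X_j,K} \to \cdots$ is a resolution of $W\Ow_{X,K}$ (Cor. 2.3).
\item[$(d)$] If $k = \Fq$, then $|U(\Fq)|$ is congruent modulo $q$ to the alternating sum of the traces of the $q$-Frobenius on the spaces $H^i_c(U)^{<1}$ (Cor. 1.3).
\end{enumerate}

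\section{Preliminaries on Witt vectors of \texorpdfstring{$\mathbb{E}_\infty$}{E-infinity}-algebras}\label{secwitt}

In this section, $R$ is a connective $\mathbb{E}_\infty$-algebra over $\Fp$, and tensor products are taken over $\Fp$. We say that a spectrum $Q$ \emph{has $r$ layers equal to $M$} if it is given a tower $Q = Q_r \to \dots \to Q_0 = 0$ in which the fiber of each map is identified with $M$.

\begin{prop}\label{witt} For each $r \geq 1$ there is a functor $R \mapsto \Wc_r(R)$ to connective spectra with the following properties, all functorial in $R$:
\begin{enumerate}
\item[$(i)$] the spectrum $\Wc_r(R)$ has $r$ layers equal to $R$;
\item[$(ii)$] the group $\pi_0 \Wc_r(R)$ is the additive group of $W_r(\pi_0 R)$;
\item[$(iii)$] for $j>0$, the group $\pi_j \Wc_r(R)$ is $(\pi_j R)^{\oplus r}$. In particular it is killed by $p$.
\end{enumerate}
\end{prop}

The proof occupies the rest of this section.

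\subsection{}\label{units} Let $\gl_1$ denote the connective spectrum of units of an $\mathbb{E}_\infty$-ring, cf. \cite{ABGHR}. For a finite dimensional nilpotent commutative $\Fp$-algebra $\fa$, without unit, we set
$$
\Un(R,\fa) = \fib\left( \gl_1(R \otimes (\Fp \oplus \fa)) \to \gl_1(R) \right).
$$
This spectrum is connective, since the map has a section. As $\fa$ is nilpotent, the space $\Omega^\infty \Un(R,\fa)$ is the whole fiber above $1$ of the map $\Omega^\infty(R \otimes (\Fp \oplus \fa)) \to \Omega^\infty R$. Translation by $1$ thus gives a natural equivalence of pointed spaces
\begin{equation}\label{translation}
\Omega^\infty(R \otimes \fa) \simeq \Omega^\infty \Un(R,\fa).
\end{equation}
Hence $\pi_0\Un(R,\fa)$ is the multiplicative group $1 + \pi_0R \otimes \fa$, whereas $\pi_j\Un(R,\fa)$ is the \emph{additive} group $\pi_jR \otimes \fa$ for $j>0$. It follows that $\Un(R,-)$ takes short exact sequences of nilpotent algebras to fiber sequences.

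\begin{lem}\label{squarezero} For vector spaces $\fa$ with the zero multiplication, there is an equivalence of spectra $\Un(R,\fa) \simeq R \otimes \fa$, natural in $R$ and in $\fa$.
\end{lem}

Indeed, both sides preserve finite products in $\fa$. For an additive category $\mathcal{A}$, composition with $\Omega^\infty$ is an equivalence between the $\infty$-categories of product preserving functors from $\mathcal{A}$ to connective spectra and from $\mathcal{A}$ to spaces (\cite{GGN}, Cor. 2.10). Therefore (\ref{translation}) lifts to spectra, naturally in $R$.

\subsection{}\label{cube} Let $N = p^{r-1}$, and let $P$ be the set of primes $\ell \leq N$ other than $p$. For $T \subseteq P$, let $d_T$ be the product of the elements of $T$. For $0 \leq n \leq N$, let $\fa_{n,T} \subseteq \Fp[t]/(t^{n+1})$ be the span of the monomials $t^e$ such that $1 \leq e \leq n$ and $d_T$ divides $e$. These algebras decrease as $T$ increases. Let $Q_n(R)$ be the total cofiber of the cube $T \mapsto \Un(R,\fa_{n,T})$, that is, the cofiber of
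$$
\operatorname*{colim}_{T \neq \emptyset} \Un(R,\fa_{n,T}) \to \Un(R,\fa_{n,\emptyset}).
$$
We define $\Wc_r(R) = Q_N(R)$.

For an integer $1 \leq e \leq N$ and a spectrum $M$, let $M\{e\}$ be the cube whose value at $T$ is $M$ if $d_T$ divides $e$ and $0$ otherwise, with identity maps between the copies of $M$. If some $\ell \in P$ divides $e$, then all edges in the direction $\ell$ are equivalences, and the total cofiber of $M\{e\}$ vanishes. Otherwise $e$ is one of the $r$ integers $1,p,\dots,p^{r-1}$, and the total cofiber is $M$.

By \ref{units} and Lemma \ref{squarezero}, the fiber of $Q_n(R) \to Q_{n-1}(R)$ is the total cofiber of $R\{n\}$. Since $Q_0(R) = 0$, this proves \ref{witt}$(i)$.

\subsection{} For $j>0$, the cube of groups $\pi_j \Un(R,\fa_{N,T})$ is the direct sum of the cubes $(\pi_jR)\{e\}$ for $1 \leq e \leq N$. For $j=0$, let $S = \pi_0R$ and let $\mathrm{AH}$ be the Artin--Hasse exponential. For $e$ prime to $p$, let $r(e)$ be the number of integers $i \geq 0$ with $ep^i \leq N$. We have the classical isomorphism of groups
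$$
\prod_{e \leq N,\ p \nmid e} W_{r(e)}(S) \to 1 + S \otimes \fa_{N,\emptyset}, \qquad (x_{e,i}) \mapsto \prod_{e,i} \mathrm{AH}(x_{e,i}t^{ep^i}).
$$
The subgroup $1 + S \otimes \fa_{N,T}$ corresponds to the factors for which $d_T$ divides $e$. So the cube of groups $\pi_0 \Un(R,\fa_{N,T})$ is the direct sum of the cubes $W_{r(e)}(S)\{e\}$, for $e \leq N$ prime to $p$.

Consequently, for each $j$, the homology of the complex attached to the cube of $j$-th homotopy groups is concentrated in degree $0$. It is $W_r(S)$ for $j=0$, and $(\pi_jR)^{\oplus r}$ for $j>0$. The spectral sequence of the total cofiber degenerates, which proves $(ii)$ and $(iii)$ of Proposition \ref{witt}.

\section{The trace ideal and the tame locus}\label{sectame}

In this section, $G$ is an arbitrary finite group.

\subsection{}\label{tate} Let $B$ be an ordinary commutative $\Fp$-algebra with an action of $G$, and let $\Tr(B) \subseteq B^G$ be the ideal of traces $\sum_{\sigma \in G} \sigma b$. The homotopy orbits, the homotopy fixed points and the Tate construction of $B$ form a fiber sequence $B_{hG} \to B^{hG} \to B^{tG}$. The transformation $(-)^{hG} \to (-)^{tG}$ is lax symmetric monoidal (\cite{NS}, Th. I.3.1). Taking connective covers, we obtain a morphism of connective $\mathbb{E}_\infty$-algebras over $\Fp$,
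$$
B^G \to \tau_{\geq 0} B^{tG},
$$
functorial in $B$. On $\pi_0$ it is the projection $B^G \to B^G/\Tr(B)$. Its fiber is still $B_{hG}$, because $B^{hG} \to B^{tG}$ is an isomorphism on negative homotopy groups. We set
$$
N_r(B) = \fib\left( \Wc_r(B^G) \to \Wc_r(\tau_{\geq 0}B^{tG}) \right).
$$
By Proposition \ref{witt}$(i)$, this spectrum has $r$ layers equal to $B_{hG}$. By $(ii)$ and $(iii)$, the spectrum $\Wc_r(B^G)$ is the discrete group $W_r(B^G)$, and the projection of $\Wc_r(\tau_{\geq 0}B^{tG})$ onto its $\pi_0$ gives a natural map $N_r(B) \to W_r(\Tr(B))$. The fiber of this map is a shift of $\tau_{\geq 1}\Wc_r(\tau_{\geq 0}B^{tG})$, so its homotopy groups are killed by $p$.

If $I$ is a $G$-stable ideal of $B$, let $N_r(B,I)$ be the fiber of $N_r(B) \to N_r(B/I)$. It has $r$ layers equal to $I_{hG}$. Since $\Tr(B) \to \Tr(B/I)$ is surjective with kernel $\Tr(B) \cap I$, we obtain a natural map
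\begin{equation}\label{localcomp}
N_r(B,I) \to W_r(\Tr(B) \cap I),
\end{equation}
whose fiber has homotopy groups killed by $p^2$.

\subsection{}\label{global} Let $X$ be a projective $k$-scheme with an action of $G$, and let $\pi : X \to X/G$ be the quotient. Let $\I$ be a $G$-stable coherent ideal of $\Ow_X$. We consider the coherent ideal
$$
\fd(\I) = \Tr(\pi_*\Ow_X) \cap \pi_*\I \subseteq \Ow_{X/G}.
$$
Choose a finite cover $(X_j)_{j \in J}$ of $X$ by $G$-stable affine open subsets. For nonempty $T \subseteq J$, let $X_T = \bigcap_{j \in T} X_j$, and set
$$
N_r(X,\I) = \lim_{\emptyset \neq T \subseteq J} N_r(\Ow_X(X_T),\I(X_T)).
$$
The cover is omitted from the notation. An equivariant morphism $f : X' \to X$ with $\I\Ow_{X'} \subseteq \I'$, together with a map $\alpha : J' \to J$ such that $f(X'_j) \subseteq X_{\alpha(j)}$, induces a map $N_r(X,\I) \to N_r(X',\I')$. Given $f$ and the cover of $X$, such a cover of $X'$ always exists.

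\begin{prop}\label{key} The spectrum $N_r(X,\I)$ has $r$ layers equal to $R\Gamma(X,\I)_{hG}$. There is a map
$$
N_r(X,\I) \to R\Gamma(X/G, W_r\fd(\I))
$$
whose fiber has homotopy groups killed by $p^{2|J|}$, for every $r$. The layers and this map are compatible with the pullbacks of \ref{global}.
\end{prop}

Indeed, the limit in \ref{global} is finite, so it preserves fiber sequences and commutes with homotopy orbits. For $\I$ and for $W_r\fd(\I)$ it is a \v{C}ech complex which computes sheaf cohomology. Finally, such a limit has a filtration of length $|J|$, by the cardinality of $T$, whose graded pieces are shifts of finite products of its terms. We apply this to the fiber of (\ref{localcomp}).

\subsection{} Let $U$ be a $k$-scheme with an action of $G$. Its \emph{wild locus} $U^{\mathrm{w}}$ is the union of the fixed loci of the subgroups of order $p$ of $G$, and its \emph{tame locus} $U^{\mathrm{t}}$ is the open complement of $U^{\mathrm{w}}$. We write
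$$
T^i(U,G) = \left( H^i_c(U^{\mathrm{t}})^{<1} \right)^G.
$$
An equivariant morphism sends the wild locus into the wild locus. So $T^i(X,G)$ is contravariant in the projective $G$-scheme $X$, and there is a functorial exact sequence
\begin{equation}\label{les}
\cdots \to T^i(X,G) \to (H^i(X)^{<1})^G \to (H^i(X^{\mathrm{w}})^{<1})^G \to T^{i+1}(X,G) \to \cdots.
\end{equation}

\begin{lem}\label{traceideal} In the situation of \ref{global}, let $U$ be the complement of the zero locus of $\I$. Then pullback by $\pi$ identifies $H^i(X/G,W\fd(\I))_K$ with $T^i(U,G)$.
\end{lem}

Indeed, let $x$ be a geometric point of a $G$-stable affine open subset $\Spec(B)$, with stabilizer $H$. The value at $x$ of the trace of $b \in B$ is $|H|\sum_{y \in Gx} b(y)$. The evaluations at the points $y$ are linearly independent, by Dedekind's lemma. So all traces vanish at $x$ if and only if $p$ divides $|H|$. If $\mathcal{J}$ is the radical ideal of $X \setminus U^{\mathrm{t}}$, it follows that $\fd(\I)$ and $(\pi_*\mathcal{J})^G$ have the same radical. We have $W((\pi_*\mathcal{J})^G) = (\pi_*W\mathcal{J})^G$, the morphism $\pi$ is affine, and taking $G$-invariants is exact over $K$. We conclude by \ref{conv}$(b)$.

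\begin{prop}\label{tameiso} Let $f : X' \to X$ be a $G$-equivariant morphism of projective $k$-schemes which induces an isomorphism $H^*(X,\Ow_X) \to H^*(X',\Ow_{X'})$. Then $T^*(X,G) \to T^*(X',G)$ is an isomorphism.
\end{prop}

Indeed, choose compatible covers, indexed by $J$ and $J'$. The map $N_r(X,\Ow_X) \to N_r(X',\Ow_{X'})$ is an equivalence on each layer, hence an equivalence. By Proposition \ref{key}, the kernel and the cokernel of
$$
H^i(X/G,W_r\fd(\Ow_X)) \to H^i(X'/G,W_r\fd(\Ow_{X'}))
$$
are killed by $p^{2|J|+2|J'|}$. Inverse limits of towers of modules of finite length are exact, so the same holds in the limit over $r$. We invert $p$ and apply Lemma \ref{traceideal}.

\begin{prop}\label{tamebound} Assume that $k = \Fq$. For any projective $k$-scheme $X$ with an action of $G$, we have
$$
m(T^i(X,G)) \leq \sum_{j \geq i} \dim_k H_{j-i}(G,H^j(X,\Ow_X)).
$$
\end{prop}

Indeed, let $h$ be the right hand side, and write $q = p^a$ and $\fd = \fd(\Ow_X)$. By the homotopy orbit spectral sequence, $H^i(R\Gamma(X,\Ow_X)_{hG})$ has at most $q^h$ elements. So $\pi_{-i}N_r(X,\Ow_X)$ has at most $q^{rh}$ elements. By Proposition \ref{key}, there is an integer $c$ such that
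\begin{equation}\label{upper}
\operatorname{length}\left( p^c H^i(X/G,W_r\fd) \right) \leq rh \quad \text{for all } r.
\end{equation}

Let $M = H^i(X/G,W\fd)$, let $V$ be the Verschiebung, and let $\overline{M}$ be the image of $M$ in $M_K = T^i(X,G)$. The kernel of $M \to H^i(X/G,W_r\fd)$ is $V^rM$. Thus $M$ is $V$-adically complete with finite quotients $M/V^rM$, and it is a finitely generated module over $W[[V^a]]$. The slopes of $V = pF^{-1}$ on $M_K$ are positive, so the characteristic polynomial of $V^a$ is a distinguished polynomial. It kills $\overline{M}$, which is therefore a free $W$-module of finite rank $d$, by Weierstrass division.

The length of $\overline{M}/V^r\overline{M}$ is $r$ times the sum of the slopes of $V$, that is $r\,m(M_K)$. Hence $p^c(\overline{M}/V^r\overline{M})$ has length at least $r\,m(M_K) - cd$. It is a subquotient of the module in (\ref{upper}). Letting $r$ tend to infinity gives $m(M_K) \leq h$.

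\section{Fixed loci in projective schemes}\label{secproj}

We now pass from the wild locus to the individual fixed loci.

\begin{lem}\label{moebius} Let $E$ be an elementary abelian $p$-group and let $f : X' \to X$ be an $E$-equivariant morphism of projective $k$-schemes. Assume that $T^*(X,G) \to T^*(X',G)$ is an isomorphism for every subgroup $G$ of $E$. Then $H^*(X^E)^{<1} \to H^*(X'^E)^{<1}$ is an isomorphism.
\end{lem}

For a subgroup $G$ of $E$, let $C(G)$ be the cone of $R\Gamma(X^G,W\Ow)_K \to R\Gamma(X'^G,W\Ow)_K$. We compute it with Godement resolutions, so that it is strictly functorial. We show that $C(E)$ is acyclic by induction on the rank $s$ of $E$. For $s=0$ this is the assumption, since $T^*(X,1) = H^*(X)^{<1}$.

Let $s \geq 1$. By (\ref{les}), the morphism $f$ induces an isomorphism on the $E$-invariants of the cohomology of the wild loci. Let $\Sigma$ be the set of subgroups of order $p$ of $E$, and for $S \subseteq \Sigma$ let $E_S$ be the subgroup which they generate. By \ref{conv}$(c)$, the total complex of
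$$
\bigoplus_{|S|=1} C(E_S)^E \to \bigoplus_{|S|=2} C(E_S)^E \to \cdots
$$
is acyclic. The terms with $E_S = E$ form a subcomplex, and the quotient is acyclic by induction. So this subcomplex is acyclic. As $E$ acts trivially on $C(E)$, the subcomplex is $C(E) \otimes_{\mathbb{Q}} \Lambda$, where $\Lambda$ is a finite complex of $\mathbb{Q}$-vector spaces whose Euler characteristic is, up to sign,
$$
\mu(E) = \sum_{E_S = E} (-1)^{|S|}.
$$
Define $\mu(G)$ by the same formula for each subgroup $G$, allowing $S = \emptyset$. Then $\sum_{H \subseteq G}\mu(H)$ is $1$ for $G=1$ and $0$ otherwise. So $\mu$ is the M\"obius function of the lattice of subspaces of $E$, and $\mu(E) = (-1)^sp^{s(s-1)/2}$ is not zero. Thus $\Lambda$ is not acyclic, and the K\"unneth formula shows that $C(E)$ is acyclic.

\subsection{}\label{proofmain} The first assertion of Theorem \ref{main} follows from Lemma \ref{moebius} and from Proposition \ref{tameiso}, applied to each subgroup of $E$. The congruence then follows from \ref{conv}$(d)$.

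\subsection{}\label{prooffloyd} We turn to Theorem \ref{floyd}. For $G = \Z/p$ we have $X^{\mathrm{w}} = X^G$, on which $G$ acts trivially. The function $m$ is nonnegative and additive in short exact sequences, so (\ref{les}) gives
$$
m(H^i(X^G)^{<1}) \leq m(H^i(X)^{<1}) + m(T^{i+1}(X,G)).
$$
By Proposition \ref{tamebound} for the trivial group, the first term is at most $\dim H^i(X,\Ow_X)$. Each homology group of $\Z/p$ with coefficients in a module is a subquotient of that module. Hence the same proposition bounds the second term by $\sum_{j>i}\dim H^j(X,\Ow_X)$, as required.

\begin{example}\label{k3} Let $k = \mathbb{F}_4$, and let $C$ be the supersingular elliptic curve $y^2+y = x^3$. Let $\omega$ be its automorphism $(x,y) \mapsto (\zeta x,y)$, where $\zeta$ is a primitive cube root of unity. The quotient of $C \times C$ by $(\omega,\omega^{-1})$ has only singularities of type $A_2$. Let $X$ be its minimal resolution. The coherent and Witt vector cohomologies of $X$ are the invariant parts of those of $C \times C$. Thus $H^1(X,\Ow_X) = 0$ and $\dim H^2(X,\Ow_X) = 1$. Since $H^2(C \times C)$ is purely of slope $1$, we have $H^i(X)^{<1} = 0$ for all $i>0$.

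The exchange of the two factors induces an action of $G = \Z/2$ on $X$. The fixed locus has dimension $1$. It contains the strict transform of the image of the diagonal, whose normalization is $C$. So $H^1(X^G)^{<1}$ surjects onto $H^1(C)^{<1}$, which has rank $2$ and slope $\frac12$. The inequality of Theorem \ref{floyd} for $i=1$ is therefore an equality.
\end{example}

\section{Modifications along a normal crossings divisor}\label{secmod}

No group acts in this section. The sheaf $\I$ studied below is an algebraic counterpart of the sheaf of analytic functions of absolute value less than $1$. Its acyclicity on polydiscs goes back to Bartenwerfer \cite{Ba} and van der Put \cite{vdP}, and related cohomology groups are studied in \cite{MRS}. As for polydiscs, we proceed one variable at a time.

\subsection{} Let $X$ be a quasi-compact separated integral scheme, and let $U \subseteq X$ be the complement of an effective Cartier divisor. A \emph{modification} of $(X,U)$ is a proper morphism $f : X' \to X$, with $X'$ integral, which is an isomorphism above $U$. Modifications form a cofiltered system. The blow-ups of ideals of finite type whose zero locus avoids $U$, called \emph{admissible} blow-ups, are cofinal in it (\cite{RG}, I.5.7.12; \cite{Stacks}, 081T).

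Let $\RZ{X}$ be the limit of the modifications of $(X,U)$. It is a spectral space, and its formation commutes with restriction to quasi-compact open subsets of $X$, cf. \cite{FK}. Let $\I_{X'}$ be the radical ideal of $X' \setminus U$. Let $\Ow$ and $\I$ be the colimits on $\RZ{X}$ of the sheaves $\Ow_{X'}$ and $\I_{X'}$. Then
$$
H^i(\RZ{X},\I) = \operatorname*{colim}_{X'} H^i(X',\I_{X'}).
$$
We also consider the quasi-coherent sheaves $\Hc^i_X = \operatorname{colim} R^if_*\I_{X'}$ on $X$.

\begin{prop}\label{rz} Let $X$ be a smooth connected separated $k$-scheme, let $D$ be a strict normal crossings divisor, and let $U = X \setminus D$. Then $H^i(X,\Ow_X(-D)) \to H^i(\RZ{X},\I)$ is an isomorphism for all $i$.
\end{prop}

The proof is given in \ref{etale} and \ref{fibration}, after the case of certain curves over a valuation ring.

\begin{lem}\label{curve} Let $R$ be a valuation ring, and let $g$ be a nonzero nonunit such that $L = R[1/g]$ is a field. Let $\fn$ be the radical of $gR$. Let $C$ be either $\Spec R[t]$ or $\Spec R[t_1,t_2]/(t_1t_2-u)$, with $u \neq 0$ in $R$. For the pair $(C,C_L)$, we have $H^0(\RZ{C},\I) = \fn\Ow(C)$ and $H^i(\RZ{C},\I) = 0$ for $i>0$.
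\end{lem}

We first treat $H^0$. Let $\varphi$ be a nonzero section of $\I_{C'}$ on a modification $C'$, so that $\varphi^e/g$ is regular on $C'$ for some $e$. The $R$-module $\Ow(C)$ is free and the closed fiber of $C$ is reduced. So $\varphi = c\varphi_0$, where $c \in L$ and where $\varphi_0 \in \Ow(C)$ is invertible at some point $z$ of the closed fiber. A valuation ring of the function field which dominates $\Ow_{C,z}$ contains $\varphi^e/g$, and its intersection with $L$ is $R$. Hence $c^e/g \in R$, and $c \in \fn$.

Let $\overline{C} \supseteq C$ be the line $\Pj^1_R$ or the conic $t_1t_2 = ut_0^2$. Its generic fiber is isomorphic to $\Pj^1_L$. We claim that
\begin{equation}\label{h1}
H^1(\RZ{\overline{C}},\I) = 0.
\end{equation}
The sheaf $\Ow[1/g]$ has the cohomology of the structure sheaf of $\Pj^1_L$. So (\ref{h1}) means that every global section of $\Ow[1/g]/\I$ comes from a constant in $L$.

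Assume first that $L$ is algebraically closed. Then every proper flat model of $\Pj^1_L$ over $R$ is dominated by a semistable model $C'$ (\cite{Te}, Th. 1.5). The fibers of $C'$ are trees of lines, so $H^1(C',\Ow_{C'}) = 0$. They are reduced, so $\I_{C'} = \fn \otimes_R \Ow_{C'}$. As $\fn$ is flat over $R$, we obtain (\ref{h1}).

In general, extend $R$ to a valuation ring $\overline{R}$ of an algebraic closure of $L$. Let $\varphi$ be a section of $\Ow_{C'}[1/g]/\I_{C'}$ on a modification $C'$ of $\overline{C}$. It is represented by functions $\varphi_j \in B_j[1/g]$ on a finite affine cover $(\Spec B_j)$. A point of $\Pj^1(L)$ extends to a section of $C'$, and after subtracting a constant in $L$ we may suppose that $\varphi$ vanishes along this section. By the previous case, $\varphi$ becomes constant on a modification of $C' \otimes_R \overline{R}$, and evaluation along the section shows that it becomes zero. By properness, there is an $e$ such that each $\varphi_j^e/g$ is integral over $B_j \otimes_R \overline{R}$. By faithful flatness it is integral over $B_j$. Then $\Spec B_j[\varphi_j,\varphi_j^e/g]$ is a modification of $\Spec B_j$ on which $\varphi_j$ is a section of $\I$. So $\varphi$ vanishes on $\RZ{\overline{C}}$, which proves (\ref{h1}).

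Now let $f : C' \to \overline{C}$ be any modification. It is flat over $R$, with fibers of dimension $1$. Higher direct images of quasi-coherent sheaves under proper morphisms vanish in degrees above the dimension of the fiber (\cite{Stacks}, 0E7D). Thus $R^if_*\I_{C'} = 0$ for $i \geq 2$, and $R^1f_*\I_{C'}$ is supported on a closed subset with finite fibers over $R$. This subset avoids any hypersurface section of $\overline{C}$ which avoids its closed fiber, so it lies in an affine open subset. Hence $R^1f_*\I_{C'}$ is generated by its global sections. These sections lift to $H^1(C',\I_{C'})$, because $H^2(\overline{C},f_*\I_{C'}) = 0$. So (\ref{h1}) implies that $\Hc^i_{\overline{C}} = 0$ for all $i>0$. Restricting to the affine open subset $C$ completes the proof of Lemma \ref{curve}.

\subsection{}\label{etale} In the situation of Proposition \ref{rz}, we have $\Hc^0_X = \Ow_X(-D)$, since $X$ is normal. We must show that $\Hc^i_X = 0$ for $i>0$.

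Let $X_1 \to X$ be \'etale, with $X_1$ connected and affine. The modifications $X_1 \times_X X'$ are cofinal among the modifications of $X_1$. Indeed, let $Z$ be a modification of $X_1$. By (\cite{RG}, I.5.2.2), its strict transform over some admissible blow-up $X'$ of $X$ is flat over $X'$. It is then flat, proper and birational over the \'etale $X'$-scheme $X_1 \times_X X'$, hence isomorphic to it. Consequently the formation of $\Hc^i_X$ commutes with \'etale base change.

It is therefore enough to prove that $H^i(\RZ{X},\I) = 0$ for $i>0$ when $X = \A^n_k$ and $D$ is defined by $g = t_1 \cdots t_s$. We argue by induction on $n$. If $s=0$ or $n=1$, every modification is an isomorphism, and there is nothing to prove.

\subsection{}\label{fibration} Let $n \geq 2$ and $s \geq 1$. We map $X$ to $S = \A^{n-1}_k$ by $(t_1,\dots,t_{n-1})$ if $s<n$, and by $(u,t_3,\dots,t_n)$ with $u = t_1t_2$ if $s=n$. In both cases $g$ is a product of distinct coordinates of $S$, and $\Ow(X)$ is a free $\Ow(S)$-module. We obtain a map $h : \RZ{X} \to \RZ{S}$. We claim that
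\begin{equation}\label{push}
Rh_*\I = \I \otimes_{\Ow(S)} \Ow(X).
\end{equation}
Cohomology of spectral spaces commutes with direct sums, so this will complete the induction.

Let $A$ be the local ring of a point of $\RZ{S}$, and let $X_A = X \times_S \Spec A$. The ring $A$ is a filtered union of coordinate rings $A_\lambda$ of affine open subsets of modifications of $S$. Every admissible blow-up of $X_A$ is a limit, with affine transition maps, of admissible blow-ups of the $X_{A_\lambda}$. So the stalk of $R^ih_*\I$ is $H^i(\RZ{X_A},\I)$. If $g$ is a unit of $A$, then (\ref{push}) is clear at this point. Assume that it is not.

Every finitely generated ideal of $A$ which contains a power of $g$ is principal. Let $\mathfrak{p} = \bigcap_e g^eA$, so that $g\mathfrak{p} = \mathfrak{p}$. Since $A$ is local, the elements outside $\mathfrak{p}$ are exactly the divisors of the powers of $g$, and they are totally ordered by divisibility. Hence $R = A/\mathfrak{p}$ is a valuation ring and $R[1/g]$ is a field. When $s=n$, the element $u$ divides $g$, so it is nonzero in $R$. Thus Lemma \ref{curve} applies to $C = X_A \otimes_A R$.

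Let $X'$ be an admissible blow-up of $X_A$. Multiplication by $g$ is bijective on the ideal $\mathfrak{p}\Ow_{X'} \subseteq \I_{X'}$. So this ideal is the direct image of its restriction to the affine scheme $X_A[1/g]$. It has no higher cohomology, and its module of global sections is $\mathfrak{p}\Ow(X_A)$. Moreover $\Ow_{X'}/\mathfrak{p}\Ow_{X'}$ has no $g$-torsion, so $C' = X' \otimes_A R$ is the strict transform of $C$. Every admissible blow-up of $C$ arises in this way, by lifting its ideal. The exact sequence
$$
0 \to \mathfrak{p}\Ow_{X'} \to \I_{X'} \to \I_{C'} \to 0
$$
and Lemma \ref{curve} show that $H^i(\RZ{X_A},\I)$ vanishes for $i>0$ and is $\sqrt{gA}\cdot\Ow(X_A)$ for $i=0$. This proves (\ref{push}), and with it Proposition \ref{rz}.

\begin{cor}\label{rzwitt} In the situation of Proposition \ref{rz}, the map $H^i(X,W_r\I_X) \to H^i(X',W_r\I_{X'})$ is injective for every modification $X'$ and all $i,r$.
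\end{cor}

Indeed, by induction on $r$, the map to the colimit over all $X'$ is an isomorphism.

\section{Fixed loci in affine spaces}\label{secaff}

Theorem \ref{affine} is the case of the following statement in which $P = \Pj^n_k$ and $D$ is a hyperplane, together with \ref{conv}$(d)$. The action is \emph{not} assumed to extend to $P$.

\begin{teo}\label{open} Let $P$ be a smooth connected projective $k$-scheme, and let $D$ be a strict normal crossings divisor such that $H^*(P,\Ow_P(-D)) = 0$. Let $U = P \setminus D$.
\begin{enumerate}
\item[$(i)$] For any finite group $G$ acting on $U$, we have $T^*(U,G) = 0$.
\item[$(ii)$] For any elementary abelian $p$-group $E$ acting on $U$, we have $H^*_c(U^E)^{<1} = 0$.
\end{enumerate}
\end{teo}

\subsection{}\label{tower} We start with $(i)$. Any projective modification $Z$ of $(P,U)$ is dominated by a projective modification to which the action of $G$ extends, namely the closure of $U$ in $\prod_{\sigma \in G} Z$ under $x \mapsto (\sigma x)_\sigma$. By Proposition \ref{rz}, the finite dimensional space $H^*(Z,\I_Z)$ maps to zero on some further modification. We can therefore find a tower
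$$
\cdots \to X_2 \to X_1 \to X_0
$$
of equivariant projective modifications of $(P,U)$ such that each map $H^*(X_a,\I_{X_a}) \to H^*(X_{a+1},\I_{X_{a+1}})$ is zero. The transition morphisms are equivariant, since they are so on $U$.

Choose compatible covers as in \ref{global}, and write $\fd_a = \fd(\I_{X_a})$. For each $r$, the colimit over $a$ of the spectra $N_r(X_a,\I_{X_a})$ vanishes, because each of its $r$ layers does. Let $c$ be twice the number of open sets in the cover of $X_0$. By Proposition \ref{key}, every element of $p^cH^i(X_0/G,W_r\fd_0)$ comes from $\pi_{-i}N_r(X_0,\I_{X_0})$. So it maps to zero in $H^i(X_a/G,W_r\fd_a)$ for $a$ large enough.

\subsection{} The integer $a$ depends on $r$, and we remove this dependence with an alteration. We may suppose that $U^{\mathrm{t}}$ is not empty. By (\cite{dJ}, Th. 4.1), there is a generically finite surjective morphism $Y \to X_0$, with $Y$ smooth, connected and projective, such that the inverse image $Y^\circ$ of $U^{\mathrm{t}}$ is the complement of a strict normal crossings divisor. The closure $Y_a$ of $Y^\circ$ in $Y \times_{X_0} X_a$ is a modification of $(Y,Y^\circ)$. Let $\I_Y$ and $\I_{Y_a}$ be the radical ideals of the complements of $Y^\circ$. Sections of $\fd_a$ vanish outside $U^{\mathrm{t}}$, so we have a commutative square
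$$
\begin{array}{ccc}
H^i(X_0/G,W_r\fd_0) & \longrightarrow & H^i(Y,W_r\I_Y) \\
\downarrow & & \downarrow \\
H^i(X_a/G,W_r\fd_a) & \longrightarrow & H^i(Y_a,W_r\I_{Y_a}).
\end{array}
$$
The right vertical map is injective by Corollary \ref{rzwitt}. By \ref{tower}, the upper horizontal map is therefore killed by $p^c$, for every $r$. We pass to the limit over $r$, invert $p$, and use Lemma \ref{traceideal}. This shows that the pullback
$$
T^i(U,G) \subseteq H^i_c(U^{\mathrm{t}})^{<1} \to H^i_c(Y^\circ)^{<1}
$$
is zero. However, $Y^\circ \to U^{\mathrm{t}}$ is a proper, surjective and generically finite morphism of smooth connected $k$-schemes. Pullback multiplies the Poincar\'e pairing of rigid cohomology \cite{Be} by the degree, so it is injective on cohomology with compact supports. Hence $T^i(U,G) = 0$, which is $(i)$.

\subsection{} For $(ii)$, let $X$ be an $E$-equivariant projective compactification of $U$, and let $Z = X \setminus U$. For each subgroup $G$ of $E$, we have an exact sequence
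$$
T^i(U,G) \to T^i(X,G) \to T^i(Z,G) \to T^{i+1}(U,G),
$$
whose outer terms vanish by $(i)$. Lemma \ref{moebius} thus applies to the inclusion $Z \to X$, and shows that $H^*(X^E)^{<1} \to H^*(Z^E)^{<1}$ is an isomorphism. Since $U^E = X^E \setminus Z^E$, this means that $H^*_c(U^E)^{<1}$ vanishes. Theorem \ref{open} is proved.

\begin{thebibliography}{ABGHR}

\bibitem[ABGHR]{ABGHR} M. Ando, A. Blumberg, D. Gepner, M. Hopkins, C. Rezk, \emph{Units of ring spectra, orientations, and Thom spectra via rigid infinite loop space theory}, J. Topol. 7 (2014).

\bibitem[AM]{AM} M. Artin, B. Mazur, \emph{Formal groups arising from algebraic varieties}, Ann. Sci. \'Ecole Norm. Sup. 10 (1977).

\bibitem[Ax]{Ax} J. Ax, \emph{Zeroes of polynomials over finite fields}, Amer. J. Math. 86 (1964).

\bibitem[Ba]{Ba} W. Bartenwerfer, \emph{Die erste ``metrische'' Kohomologiegruppe glatter affinoider R\"aume}, Indag. Math. 40 (1978).

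\bibitem[Be]{Be} P. Berthelot, \emph{Dualit\'e de Poincar\'e et formule de K\"unneth en cohomologie rigide}, C. R. Acad. Sci. Paris 325 (1997).

\bibitem[BBE]{BBE} P. Berthelot, S. Bloch, H. Esnault, \emph{On Witt vector cohomology for singular varieties}, Compos. Math. 143 (2007).

\bibitem[CR]{CR} A. Chatzistamatiou, K. R\"ulling, \emph{Higher direct images of the structure sheaf in positive characteristic}, Algebra Number Theory 5 (2011).

\bibitem[dJ]{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[DK]{DK} I. Dolgachev, J. Keum, \emph{Wild $p$-cyclic actions on K3-surfaces}, J. Algebraic Geom. 10 (2001).

\bibitem[Es]{Es} H. Esnault, \emph{Varieties over a finite field with trivial Chow group of $0$-cycles have a rational point}, Invent. Math. 151 (2003).

\bibitem[Fl]{Fl} E. E. Floyd, \emph{On periodic maps and the Euler characteristics of associated spaces}, Trans. Amer. Math. Soc. 72 (1952).

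\bibitem[FK]{FK} K. Fujiwara, F. Kato, \emph{Foundations of rigid geometry I}, EMS Monographs in Mathematics, 2018.

\bibitem[GGN]{GGN} D. Gepner, M. Groth, T. Nikolaus, \emph{Universality of multiplicative infinite loop space machines}, Algebr. Geom. Topol. 15 (2015).

\bibitem[Ha]{Ha} O. Haution, \emph{Fixed point theorems involving numerical invariants}, Compos. Math. 155 (2019).

\bibitem[IZ]{IZ} L. Illusie, W. Zheng, \emph{Odds and ends on finite group actions and traces}, Int. Math. Res. Not. (2013).

\bibitem[MRS]{MRS} A. Merici, K. R\"ulling, S. Saito, \emph{Birational and $\mathbf{A}^1$-invariant lattices in the cohomology of the structure sheaf over non-archimedean fields}, arXiv:2605.22046.

\bibitem[NS]{NS} T. Nikolaus, P. Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018).

\bibitem[RG]{RG} M. Raynaud, L. Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. 13 (1971).

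\bibitem[Se]{Se} J.-P. Serre, \emph{How to use finite fields for problems concerning infinite fields}, Contemp. Math. 487 (2009).

\bibitem[Sm]{Sm} P. A. Smith, \emph{Transformations of finite period}, Ann. of Math. 39 (1938).

\bibitem[Stacks]{Stacks} The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem[Sy]{Sy} P. Symonds, \emph{Smith theory for algebraic varieties}, Algebr. Geom. Topol. 4 (2004).

\bibitem[Te]{Te} M. Temkin, \emph{Stable modification of relative curves}, J. Algebraic Geom. 19 (2010).

\bibitem[vdP]{vdP} M. van der Put, \emph{Cohomology on affinoid spaces}, Compos. Math. 45 (1982).

\end{thebibliography}

\end{document}
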